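\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\sh}{\mathbin{\sqcup\mkern-3mu\sqcup}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}

\title[A Paley--Wiener theorem for path signatures]{A Paley--Wiener theorem and the length conjecture for path signatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a tensor series over a real Banach space is the signature of a path of length at most $L$ precisely if it satisfies the shuffle identities and its $n$-th term has injective norm at most $L^n/n!$. This answers, for paths of finite length, the question of Hambly and Lyons on the range of the signature. We then prove the length conjecture for all reduced paths, in every Banach space and for every reasonable tensor norm. The proofs adapt a mechanism from $SU(2)$-valued nonlinear Fourier analysis, which combines unitarity for real parameters with the maximum principle. We also recover any reduced path in Euclidean space from a family of reproducing kernels, solve the moment problem for random paths of bounded length, and show that no weaker decay condition guarantees even a rough path.
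\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $V$ be a real Banach space. By a path we mean a continuous map $\gamma$ from a compact interval to $V$ whose length $|\gamma|$ is finite. Its signature $S(\gamma)$ is the sequence given by $S_0(\gamma)=1$ and
\begin{equation}
S_n(\gamma):=\int\limits_{t_1<\dots<t_n} d\gamma(t_1)\otimes\dots\otimes d\gamma(t_n)\, .
\end{equation}
The integral converges in the projective tensor norm, and
\begin{equation}\label{decay}
\|S_n(\gamma)\|_\pi\le |\gamma|^n/n!\, .
\end{equation}
We view a tensor $x$ of order $n$ as an $n$-linear form on $V^*$ and write its arguments as a word $f_1\cdots f_n$. The injective norm of $x$ is
\[
\|x\|_\epsilon:=\sup\{|x(f_1\cdots f_n)|:\ \|f_1\|,\dots,\|f_n\|\le 1\}\, .
\]
We call a norm on $V^{\otimes n}$ reasonable if it lies between the injective and the projective norm. An example is the Hilbert--Schmidt norm when $V$ is a Hilbert space.

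A tensor series is a sequence $g=(g_n)_{n\ge 0}$ with $g_n$ in the injective completion of $V^{\otimes n}$. We write $g(w)=g_n(w)$ for a word $w$ of length $n$ and extend linearly. The series is group-like if $g_0=1$ and, for all words $w,w'$,
\begin{equation}\label{shuffle}
g(w)g(w')=g(w\sh w')\, ,
\end{equation}
where $w\sh w'$ is the sum of all interlacings of $w$ and $w'$. Signatures are group-like \cite{Chen,Ree}. Define the type of a tensor series by
\begin{equation}\label{type}
\ell(g):=\limsup_{n\to\infty}\,(n!\,\|g_n\|_\epsilon)^{1/n}\, .
\end{equation}

Hambly and Lyons \cite{HL} determined when two paths in $\R^d$ have the same signature, and asked which tensor series are signatures. Our first theorem says that the two evident necessary conditions \eqref{decay} and \eqref{shuffle} are sufficient.

\begin{theorem}\label{range}
Let $g$ be a tensor series over a real Banach space $V$ and let $0\le L<\infty$. The following statements are equivalent:
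\begin{enumerate}
\item The series $g$ is the signature of a path in $V$ of length at most $L$.
\item The series $g$ is group-like and $\|g_n\|_\epsilon\le L^n/n!$ for all $n\ge 1$.
\item The series $g$ is group-like and $\ell(g)\le L$.
\end{enumerate}
\end{theorem}

As in the Paley--Wiener theorem, exponential type corresponds exactly to size in physical space. The closest earlier description of the range known to us is that of Le Donne and Z\"ust \cite{LZ}, in which the Carnot--Carath\'eodory norms of all truncations of $g$ are required to be bounded. Those norms are themselves defined by minimizing over paths, whereas (2) and (3) involve only the coefficients of $g$.

An $\R$-tree is a metric space in which any two points are joined by a unique arc, and this arc is isometric to an interval. A path is tree-like if it factors continuously through a closed curve in an $\R$-tree. It is reduced if none of its nonconstant restrictions to subintervals is tree-like. Reduced paths are the canonical representatives of signatures \cite{HL,BGLY}. The next theorem is known as the length conjecture. It originates in \cite{HL} and was formulated for general tensor norms by Chang, Lyons and Ni \cite{CLN}.

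\begin{theorem}\label{length}
Let $\gamma$ be a reduced path in a real Banach space. For any choice of reasonable norms on the tensor powers,
\begin{equation}\label{lengthcon}
\lim_{n\to\infty}\,(n!\,\|S_n(\gamma)\|)^{1/n}=|\gamma|\, .
\end{equation}
\end{theorem}

In Euclidean space, length formulas of this kind were proved for paths whose unit speed parametrization is $C^1$ or smoother in \cite{HL,LX1,CMT}. Boedihardjo and Geng \cite{BG2} treated planar paths under a local restriction on the direction of the tangent. That the limit in \eqref{lengthcon} exists and is positive for nonconstant reduced paths was shown, for the usual tensor norms, in \cite{CLN,BG1}. Theorem \ref{length} identifies the limit with no assumption on the tangent, the dimension or the norm.

Now let $V$ be a finite dimensional Euclidean space. Fix a linear map $c$ from $V$ to the traceless Hermitian $N\times N$ matrices such that $c(v)^2=\|v\|^2I$. For $V=\R^3$ one may take the Pauli matrices. Define the spin development of a group-like series $g$ of finite type to be the entire function
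\begin{equation}\label{spin}
T_g(z):=\sum_{n\ge 0}(iz)^n c^{(n)}(g_n)\, ,\qquad c^{(n)}(v_1\otimes\dots\otimes v_n):=c(v_1)\cdots c(v_n)\, .
\end{equation}
This single function determines the reduced path. Let $H^2\subset L^2(\R;\C^N)$ be the Hardy space of the upper half plane.

\begin{theorem}\label{inversion}
Let $\gamma:[0,L]\to V$ be a reduced path of unit speed in a finite dimensional Euclidean space, with $\gamma(0)=0$ and signature $g$. Then
\begin{equation}\label{invcon1}
L=\limsup_{y\to\infty}y^{-1}\log\|T_g(iy)\|\, .
\end{equation}
For $0\le s\le L$, let $\mathcal H_s$ be the space of all $f\in H^2$ orthogonal to both $e^{2isz}H^2$ and $e^{iLz}T_gH^2$. This is a Hilbert space of entire functions, and its matrix reproducing kernel $K_s$ satisfies
\begin{equation}\label{invcon2}
c(\gamma(s))=2\pi K_s(0,0)-sI\, .
\end{equation}
\end{theorem}

Lyons and Xu inverted the signature for piecewise linear and $C^1$ paths \cite{LX1,LX2}. Approximation schemes for general paths, which use the full signature, are given in \cite{Geng,LZ}.

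Theorem \ref{range} also solves the analog of the Hausdorff moment problem for paths. The corresponding uniqueness question was treated by Chevyrev and Lyons \cite{CL}.

\begin{theorem}\label{moments}
Let $V$ be finite dimensional and $0\le L<\infty$. A tensor series $\mu$ is the expected signature of a random path of length at most $L$ if and only if $\mu_0=1$, $\ell(\mu)\le L$, and $\mu(u\sh u)\ge 0$ for every real linear combination $u$ of words.
\end{theorem}

The signature of a weakly geometric $p$-rough path is group-like and decays like $C^n/\Gamma(1+n/p)$, see \cite{FV} for this theory. One might expect a converse in the style of Theorem \ref{range}. Our last theorem shows that there is none for any $p>1$. We do not describe the range of the signature on rough paths.

\begin{theorem}\label{sharp}
Let $(\omega_n)$ be positive numbers tending to infinity. There is a group-like series $g$ over $\R^2$ with $\|g_n\|_\pi\le\omega_n^n/n!$ for all $n\ge 1$ which is not the signature of a weakly geometric $p$-rough path for any $1\le p<\infty$.
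\end{theorem}

Our method comes from the work of Alexis, Mnatsakanyan and Thiele \cite{AMT} on $SU(2)$-valued nonlinear Fourier series. Their transfer matrices are unitary on the circle, so the maximum principle bounds them nearby in terms of the degree alone. A telescoping identity, the Christoffel--Darboux formula, then localizes the reproducing kernel, see \cite[Lemmas 5--7]{AMT}. These bounds are unavailable for noncompact groups such as $SU(1,1)$, which are the groups used for the length conjecture in \cite{HL,LX1,BG2}. We carry out the same steps with the type in place of the degree: unitarity in Lemma \ref{unitary}, the resulting derivative bound in Lemma \ref{bernstein}, telescoping in Lemma \ref{telescope}, and localization in Lemma \ref{propagation}. The appendix identifies the series of \cite{AMT} with spin developments of polygons.

Several other ingredients have earlier sources. Unitary developments of signatures, and the fact that they separate points, appear in \cite{CL}. Bernstein inequalities for commutators are a standard tool for functions of one operator \cite{AP}, and measuring distance by commutators is an idea of Connes \cite{Connes}. Hyperbolic geometry was introduced to the subject in \cite{HL}. The comparison of types and determinants in the proof of Theorem \ref{inversion} is modeled on the classical criterion for unicellularity of Volterra operators \cite{Brodskii}.

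\section{Developments generated by a group-like series}

We use the following standard facts, see \cite{FV,Reutenauer}. The signature is invariant under translation and reparametrization of the path. Iterated integrals are continuous under uniform convergence of paths with bounded Lipschitz constants. The group-like series form a group under the product $(gh)_n=\sum_j g_j\otimes h_{n-j}$, with inverse
\begin{equation}\label{antipode}
g^{-1}(f_1\cdots f_n)=(-1)^ng(f_n\cdots f_1)\, .
\end{equation}
Concatenation of paths corresponds to the product of signatures, and a line segment with increment $v$ has signature $e^v$.

The definitions \eqref{shuffle} and \eqref{type} make sense for sequences of bounded multilinear forms on any real normed space $Y$. Let $\G(Y)$ be the set of such sequences which are group-like and of finite type. Our main example is $Y=V^*$. The inequality \eqref{supermult} below is from \cite{CLN}.

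\begin{lemma}\label{metric}
Let $g\in\G(Y)$ and $b_n:=n!\,\|g_n\|_\epsilon$. Then
\begin{equation}\label{supermult}
b_nb_m\le b_{n+m}\, ,
\end{equation}
\begin{equation}\label{typesup}
\ell(g)=\sup_{n\ge 1}b_n^{1/n}\, .
\end{equation}
The set $\G(Y)$ is a group, and $d(g,h):=\ell(g^{-1}h)$ is a metric on it with
\begin{equation}\label{firstlevel}
\|g_1-h_1\|\le d(g,h)\, .
\end{equation}
\end{lemma}

\begin{proof}
Two words of lengths $n$ and $m$ have $\binom{n+m}{n}$ interlacings, so \eqref{shuffle} gives \eqref{supermult}. Hence $b_n^{1/n}\le b_{kn}^{1/(kn)}$ for all $k\ge 1$, which gives \eqref{typesup}. By \eqref{typesup} and the binomial formula, $\ell(gh)\le\ell(g)+\ell(h)$. By \eqref{antipode}, $\ell(g^{-1})=\ell(g)$. Finally, \eqref{typesup} shows that $\ell(g)=0$ only if $g=1$, and it implies \eqref{firstlevel} because $(g^{-1}h)_1=h_1-g_1$.
\end{proof}

For a path $\gamma$ in $Y^*$ whose parameter interval begins at $0$, define its signature curve in $\G(Y)$ by $p(t):=S(\gamma|_{[0,t]})$, where only letters in $Y$ are used. If $\gamma$ is $L$-Lipschitz, then so is $p$, by \eqref{decay}. If moreover the interval is $[0,1]$ and $\ell(p(1))=L$, then the triangle inequality forces
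\begin{equation}\label{geodesic}
d(p(s),p(t))=L|s-t|\, .
\end{equation}

We quote three classical results on entire functions. They are the Phragm\'en--Lindel\"of principle and Bernstein's inequality \cite[Chapters 6 and 11]{Boas}, and the regular growth of functions in the Cartwright class \cite[Lectures 15 and 16]{Levin}.

\begin{lemma}\label{entire}
Let $h\not\equiv 0$ be entire of exponential type with $|h|\le 1$ on $\R$. Let
\[
\tau_\pm:=\limsup_{y\to\infty}y^{-1}\log|h(\pm iy)|\, ,\qquad \tau\ge\max(\tau_+,\tau_-,0)\, .
\]
Then $|h(z)|\le e^{\tau|\Im z|}$ for all $z$, and $|h'(0)|\le\tau$. Moreover, $y^{-1}\log|h(iy)|$ tends to $\tau_+$ as $y\to\infty$ outside a set of density zero.
\end{lemma}

For the rest of this section, let $V$ be finite dimensional and $g\in\G(V^*)$. Let $A$ be a real linear map from $V$ to the bounded operators on a complex Hilbert space. With $A^{(n)}$ defined as in \eqref{spin}, the development of $g$ is
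\[
g[A]:=\sum_{n\ge 0}A^{(n)}(g_n)\, .
\]
For any representation of $A$ as a finite sum $A(v)=\sum_jf_j(v)A_j$ with $f_j\in V^*$, we have
\begin{equation}\label{expand}
g[A]=\sum_{n\ge 0}\ \sum_{j_1,\dots,j_n}g(f_{j_1}\cdots f_{j_n})A_{j_1}\cdots A_{j_n}\, .
\end{equation}
By \eqref{typesup}, the norms of the terms add up to at most $\exp(\ell(g)\sum_j\|f_j\|\|A_j\|)$. In particular, $(gh)[A]=g[A]h[A]$, and
\[
Dg[A;B]:=\frac{d}{dz}\,g[A+zB]\,\Big|_{z=0}
\]
is linear and norm continuous in $B$. We call $A$ skew if every $A(v)$ is skew-adjoint.

\begin{lemma}\label{unitary}
If $A$ is skew, then $g[A]$ is unitary.
\end{lemma}

\begin{proof}
Choose the $A_j$ in \eqref{expand} skew-adjoint. As $g$ is real, taking adjoints and using \eqref{antipode} gives $g[A]^*=g^{-1}[A]=g[A]^{-1}$.
\end{proof}

The bound in the next lemma does not depend on $A$. The special form of $B$ is what allows us to work with the injective norm.

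\begin{lemma}\label{bernstein}
Let $A$ be skew. Let $B(v)=\sum_{m=1}^Mh_m(v)P_m$, where $h_m\in V^*$ have norm at most one and $P_m$ are orthogonal projections with mutually orthogonal ranges. Then
\begin{equation}\label{bernsteincon}
\|Dg[A;B]\|\le\ell(g)\, .
\end{equation}
\end{lemma}

\begin{proof}
Write $A(v)=\sum_jf_j(v)A_j$ with $\|f_j\|\le 1$, and set $a:=\sum_j\|A_j\|$. Expand $(A+izB)^{(n)}(g_n)$ as in \eqref{expand}. Consider the terms in which $r$ prescribed positions carry factors from $A$. The other positions form at most $r+1$ runs of consecutive projections, and the term vanishes unless the index $m$ is constant on each run. Hence
\[
\|(A+izB)^{(n)}(g_n)\|\le\|g_n\|_\epsilon\sum_{r=0}^n\binom nr a^r|z|^{n-r}M^{r+1}=M(|z|+Ma)^n\|g_n\|_\epsilon\, .
\]
Summing with \eqref{typesup}, we obtain
\[
\|g[A+izB]\|\le Me^{\ell(g)Ma}\,e^{\ell(g)|z|}\, .
\]
For real $z$, the operator $g[A+izB]$ is unitary by Lemma \ref{unitary}. Thus, for unit vectors $\xi,\eta$, Lemma \ref{entire} with $\tau=\ell(g)$ bounds the derivative of $\langle g[A+izB]\xi,\eta\rangle$ at the origin by $\ell(g)$. This proves \eqref{bernsteincon}.
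\end{proof}

\begin{lemma}\label{telescope}
Let $\Phi$ be a bounded operator and $B(v)=A(v)\Phi-\Phi A(v)$. Then
\[
Dg[A;B]=g[A]\Phi-\Phi g[A]\, .
\]
\end{lemma}

\begin{proof}
Apply to each term of \eqref{expand} the telescoping identity
\[
\sum_{r=1}^nA_{j_1}\cdots A_{j_{r-1}}(A_{j_r}\Phi-\Phi A_{j_r})A_{j_{r+1}}\cdots A_{j_n}=A_{j_1}\cdots A_{j_n}\Phi-\Phi A_{j_1}\cdots A_{j_n}\, .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{range}, finite dimensions}\label{sec:finite}

In Theorem \ref{range}, (1) implies (2) by \eqref{decay}, and (2) clearly implies (3). In this section we prove that (3) implies (1) when $V$ is finite dimensional. Fix $g\in\G(V^*)$.

Let $A$ be a skew map with values in the $N\times N$ matrices, for some $N\ge 1$. By Lemma \ref{unitary}, the matrix $k:=g[A]$ lies in the unitary group $U(N)$. For $v\in V$ and smooth functions $\phi$ on $U(N)$, define
\[
X(v)\phi(x):=\frac{d}{dt}\,\phi(xe^{tA(v)})\Big|_{t=0}\, .
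\]
We first show that $k$ is close to the identity when distance is measured along these vector fields.

\begin{lemma}\label{propagation}
Let $\phi$ be a smooth real function on $U(N)$ with $|X(v)\phi|\le\|v\|$ everywhere for all $v\in V$. Then
\begin{equation}\label{propcon}
|\phi(k)-\phi(I)|\le\ell(g)\, .
\end{equation}
\end{lemma}

\begin{proof}
We work in $L^2(U(N))$ with Haar measure. Let $R$ be the unitary operator $R\xi(x):=\xi(xk)$. Let $E_m$ be the space of polynomials of degree at most $m$ in the entries of $x$ and their conjugates. It is finite dimensional and invariant under right translations. Hence each $X(v)$ restricts to a skew-adjoint operator on $E_m$, and $g[X]$ is defined on all polynomials.

We claim that $g[X]=R$ on polynomials. By the Leibniz rule, \eqref{expand} and \eqref{shuffle}, we have $g[X](\xi\eta)=(g[X]\xi)(g[X]\eta)$. As $g$ is real, $g[X]$ commutes with complex conjugation. It thus suffices to check the claim on the entries of $x$, where it follows from
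\[
X(v_1)\cdots X(v_n)x=xA(v_1)\cdots A(v_n)\, .
\]

Fix $m$ and let $P$ be the orthogonal projection onto $E_m$. Define the bounded operators
\[
\tilde A(v):=X(v)P\, ,\qquad B(v)\xi:=(X(v)\phi)\,\xi\, ,\qquad \Phi\xi:=P(\phi\, P\xi)\, .
\]
Then $\tilde A$ is skew and commutes with $P$. The functional $v\mapsto X(v)\phi(x)$ lies in the unit ball of $V^*$ and depends continuously on $x$. Approximating this function of $x$ uniformly by simple functions with values in the unit ball, we see that $B$ is a norm limit of maps as in Lemma \ref{bernstein}. Therefore
\begin{equation}\label{prop1}
\|Dg[\tilde A;PBP]\|=\|P\,Dg[\tilde A;B]\,P\|\le\ell(g)\, .
\end{equation}
For $\xi,\eta\in E_m$, integration by parts gives
\[
\langle(\tilde A(v)\Phi-\Phi\tilde A(v))\xi,\eta\rangle=\langle X(v)(\phi\xi)-\phi X(v)\xi,\eta\rangle=\langle B(v)\xi,\eta\rangle\, .
\]
Thus $PB(v)P=\tilde A(v)\Phi-\Phi\tilde A(v)$. By the claim, $g[\tilde A]$ equals $R$ on $E_m$. Lemma \ref{telescope} and \eqref{prop1} now give, for $\xi,\eta\in E_m$,
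\[
|\langle R(\phi\xi)-\phi R\xi,\eta\rangle|\le\ell(g)\|\xi\|\|\eta\|\, .
\]
The union of the spaces $E_m$ is dense by the Stone--Weierstrass theorem, so this holds for all $\xi,\eta\in L^2(U(N))$. We have
\[
(R(\phi\xi)-\phi R\xi)(x)=(\phi(xk)-\phi(x))R\xi(x)\, .
\]
As $R$ is unitary and $\phi$ is continuous, $|\phi(xk)-\phi(x)|\le\ell(g)$ for every $x$. Taking $x=I$ proves the lemma.
\end{proof}

Let $\Gamma_L$ be the set of $L$-Lipschitz paths $\gamma:[0,1]\to V$ with $\gamma(0)=0$. It is compact in the uniform topology, and it contains every path of length at most $L$ up to translation and reparametrization. By \eqref{decay}, the map $\gamma\mapsto S(\gamma)[A]$ is continuous on $\Gamma_L$.

\begin{lemma}\label{reach}
For each $L>\ell(g)$ there is $\gamma\in\Gamma_L$ with $S(\gamma)[A]=g[A]$.
\end{lemma}

\begin{proof}
Suppose $k=g[A]$ is not in the compact set $Q:=\{S(\gamma)[A]:\gamma\in\Gamma_L\}$. Pick an open neighborhood $\Omega$ of $I$ in $U(N)$ such that $\Omega^{-1}\Omega k$ is disjoint from $Q$. With $\inf\emptyset=\infty$, define
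\[
\phi_0(x):=\min\big(L,\ \inf\{|\gamma|:\ x\in\Omega\, S(\gamma)[A]\}\big)\, .
\]
The sets $\{\phi_0<r\}$ are open, so $\phi_0$ is Borel. It equals $0$ on $\Omega$ and $L$ on $\Omega k$. Appending a segment with increment $\pm v$ to a path shows
\begin{equation}\label{reach1}
|\phi_0(xe^{A(v)})-\phi_0(x)|\le\|v\|\, .
\end{equation}
Let $\chi$ be a smooth probability density supported in $\Omega$ and set
\[
\phi(x):=\int_{U(N)}\chi(y)\phi_0(yx)\,dy\, .
\]
Then $\phi$ is smooth and inherits \eqref{reach1}, so Lemma \ref{propagation} applies. But $\phi(I)=0$ and $\phi(k)=L$, which contradicts \eqref{propcon}.
\end{proof}

We now let $A$ range over all skew matrix valued maps of all sizes, and $L$ over all numbers larger than $\ell(g)$. Consider the compact sets
\[
\{\gamma\in\Gamma_L:\ S(\gamma)[A]=g[A]\}\, .
\]
Finitely many of them have a common element, by Lemma \ref{reach} applied to the direct sum of the maps $A$ and the least of the numbers $L$. Hence all of them have a common element $\gamma$, which lies in $\Gamma_{\ell(g)}$.

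Replacing $A$ by $tA$ and comparing powers of $t$, we obtain
\begin{equation}\label{separate}
A^{(n)}(g_n-S_n(\gamma))=0
\end{equation}
for all $n$ and all skew matrix valued $A$. The left side is a holomorphic polynomial in the entries of $A$, and the skew-Hermitian matrices are a real form of the space of complex matrices. So \eqref{separate} holds for all matrix valued $A$. Let $A(v)$ be the matrix of size $n+1$ with superdiagonal $f_1(v),\dots,f_n(v)$ and zeros elsewhere. The upper right entry of \eqref{separate} says that $g$ and $S(\gamma)$ agree on the word $f_1\cdots f_n$. Thus $g=S(\gamma)$, and Theorem \ref{range} holds in finite dimensions.

\section{The spin development and the four point condition}

A pseudometric $\delta$ satisfies the four point condition if for all $x_1,\dots,x_4$, with $\delta_{jk}=\delta(x_j,x_k)$,
\begin{equation}\label{four}
\delta_{12}+\delta_{34}\le\max(\delta_{13}+\delta_{24},\ \delta_{14}+\delta_{23})\, .
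\end{equation}
A metric space is an $\R$-tree if and only if it is connected and satisfies \eqref{four}, see \cite[Chapter 3]{Evans}. Real hyperbolic space satisfies \eqref{four} up to an additive constant \cite[Chapter III.H]{BH}.

Let $V$ be finite dimensional and Euclidean, and let $c$ be as in \eqref{spin}, so that $T_g(z)=g[izc]$. We recall the spin model of hyperbolic space. The matrices $c(v)$ generate a real Lie algebra isomorphic to $\mathfrak{so}(\dim V,1)$. Let $\Sigma$ be the corresponding connected matrix group. By the Cartan decomposition, each $M\in\Sigma$ equals $e^{c(v)}$ times a unitary element of $\Sigma$ for some $v\in V$. The quotient of $\Sigma$ by its unitary subgroup is real hyperbolic space, and we normalize its metric so that the coset of $M$ has distance $\|v\|$ from the coset of $I$.

As $c(v)$ is traceless with square $\|v\|^2I$, half of the singular values of $M$ equal $e^{\|v\|}$ and half equal $e^{-\|v\|}$. In particular, $\|M^{-1}\|=\|M\|$, and $\log\|M^{-1}M'\|$ is the hyperbolic distance between the cosets of $M$ and $M'$.

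By Section \ref{sec:finite}, each $g\in\G(V^*)$ is the signature of some $\gamma\in\Gamma_{\ell(g)}$. Then $T_g(z)$ is the value at time one of the solution of
\begin{equation}\label{ode}
M'(t)=izM(t)c(\gamma'(t))\, ,\qquad M(0)=I\, .
\end{equation}
Hence $\det T_g=1$, and $T_g(iy)\in\Sigma$ for real $y$. Define
\[
\tau(g):=\limsup_{y\to\infty}y^{-1}\log\|T_g(iy)\|\, .
\]

\begin{lemma}\label{spintype}
For all $g\in\G(V^*)$, we have $\tau(g)=\ell(g)$ and
\begin{equation}\label{spinbound}
\|T_g(z)\|\le e^{\tau(g)|\Im z|}\, .
\end{equation}
\end{lemma}

\begin{proof}
Gronwall's inequality for \eqref{ode} gives $\|T_g(z)\|\le e^{\ell(g)|z|}$, so $0\le\tau(g)\le\ell(g)$. As $T_g$ is unitary on $\R$, we have $T_g(\bar z)^*=T_g(z)^{-1}$ and thus $\|T_g(-iy)\|=\|T_g(iy)\|$. Lemma \ref{entire}, applied to matrix coefficients of $T_g$, gives \eqref{spinbound} and
\begin{equation}\label{spin1}
\|g_1\|=\|T_g'(0)\|\le\tau(g)\, .
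\end{equation}
Applied to an entry of maximal growth, it also shows that $y^{-1}\log\|T_g(iy)\|$ tends to $\tau(g)$ outside a set of density zero. Finitely many such limits can be taken along a common sequence of values $y$. Dividing the approximate four point condition of hyperbolic space by $y$, we conclude that $(g,h)\mapsto\tau(g^{-1}h)$ is a pseudometric satisfying \eqref{four}.

Now fix $g=S(\gamma)$ with $\gamma\in\Gamma_L$, and let $p$ be the signature curve of $\gamma$. Set $\delta(s,t):=\tau(p(s)^{-1}p(t))$. By \eqref{spin1},
\[
\|\gamma(s)-\gamma(t)\|\le\delta(s,t)\le L|s-t|\, .
\]
The metric quotient $\mathcal T$ of $([0,1],\delta)$ is connected and satisfies \eqref{four}, so it is an $\R$-tree. With $q$ the quotient map, we have $\gamma=\psi\circ q$ for a $1$-Lipschitz map $\psi:\mathcal T\to V$. Let $\sigma$ parametrize the arc from $q(0)$ to $q(1)$ at constant speed. The path $\psi\circ\sigma$ has length at most $\delta(0,1)=\tau(g)$. By \eqref{decay}, the inequality $\ell(g)\le\tau(g)$ will follow from
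\begin{equation}\label{spin2}
S(\psi\circ\sigma)=S(\gamma)\, .
\end{equation}

We show \eqref{spin2} by polygonal approximation, as in \cite{HL}. Let $q_m$ agree with $q$ at the times $j/m$ and follow arcs at constant speed in between. Its image is a finite tree containing the image of $\sigma$. Divide this tree into edges of length at most $1/m$, so that all branch points and all points $q(j/m)$ are vertices. Let $\psi_m$ agree with $\psi$ at the vertices and be affine on the edges. Then $\psi_m$ is $1$-Lipschitz. The edge path $q_m$ reduces to $\sigma$ by successively deleting an edge followed by its reverse. As $e^ve^{-v}=1$, we obtain $S(\psi_m\circ q_m)=S(\psi_m\circ\sigma)$. These two paths converge uniformly to $\gamma$ and $\psi\circ\sigma$, respectively, with bounded Lipschitz constants. This proves \eqref{spin2} and the lemma.
\end{proof}

The tree structure of the set of signatures is known \cite{HL,BGLY,LZ}. We obtain it for the metric $d$, in the generality we need.

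\begin{lemma}\label{tree}
For every real normed space $Y$, the metric $d$ on $\G(Y)$ satisfies \eqref{four}. In particular, every connected subset of $\G(Y)$ is an $\R$-tree.
\end{lemma}

\begin{proof}
Let first $Y$ be finite dimensional. By Section \ref{sec:finite}, \eqref{geodesic} and left invariance of $d$, any two points of $\G(Y)$ are joined by an arc isometric to an interval. If the norm is Euclidean, then $d$ satisfies \eqref{four} by Lemma \ref{spintype} and its proof, so arcs are unique. Passing to another norm on $Y$ changes $d$ by a bounded factor. Hence arcs remain unique, $\G(Y)$ is an $\R$-tree, and \eqref{four} holds.

For general $Y$, \eqref{typesup} shows that $\ell(g)$ is the increasing limit of $\ell(g|_W)$ along the directed set of finite dimensional subspaces $W\subset Y$. Condition \eqref{four} passes to this limit.
\end{proof}

\section{Proof of Theorem \ref{range}, Banach spaces}

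Let $g$ be a group-like tensor series of finite type over a Banach space $V$. We may assume $L=\ell(g)>0$. For each finite dimensional $W\subset V^*$, Section \ref{sec:finite} provides an $L$-Lipschitz path $\gamma_W:[0,1]\to W^*$ starting at $0$ with signature $g|_W$. By the theorems of Arzel\`a--Ascoli and Tychonoff, there is a subnet along which $t\mapsto\gamma_W(t)(f)$ converges uniformly for each $f\in V^*$. The limits define an $L$-Lipschitz path $\gamma:[0,1]\to V^{**}$, whose signature agrees with $g$ on words with letters in $V^*$. It remains to show that $\gamma$ takes values in $V$.

By the Krein--\v Smulian theorem, an element of $V^{**}$ lies in $V$ if it is weak-$*$ continuous on the unit ball of $V^*$. So let $(h_\alpha)$ be a bounded net in $V^*$ tending weak-$*$ to zero. By Arzel\`a--Ascoli, it suffices to show that if $t\mapsto\gamma(t)(h_\alpha)$ converges uniformly to a function $\eta$, then $\eta=0$.

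Let $Y:=V^*\oplus\R$. Let $p$ and $\tilde p$ be the signature curves in $\G(Y)$ of the Lipschitz paths $(\gamma,0)$ and $(\gamma,\eta)$ in $Y^*$. Each $g_n$ is a limit in injective norm of finite tensors, so it is jointly weak-$*$ continuous on bounded sets. Therefore
\[
\tilde p(1)\big((f_1,r_1)\cdots(f_n,r_n)\big)=\lim_\alpha g\big((f_1+r_1h_\alpha)\cdots(f_n+r_nh_\alpha)\big)=g(f_1\cdots f_n)\, ,
\]
which means $\tilde p(1)=p(1)$. The curves $p$ and $\tilde p$ have the same restriction to letters in $V^*$, and this restriction is injective by \eqref{geodesic}. Thus $p$ and $\tilde p$ are arcs with the same endpoints. By Lemma \ref{tree}, they have the same image. Evaluating at the letter $(0,1)$ gives $\eta=0$. Theorem \ref{range} is now proved in full.

\section{Proof of Theorem \ref{length}}

We may assume that $\gamma$ is nonconstant, starts at $0$, and is parametrized by arclength on $[0,L]$. Let $p$ be its signature curve in $\G(V^*)$ and $g:=p(L)$. By Lemma \ref{tree}, the image of $p$ is an $\R$-tree. By \eqref{firstlevel}, the path $\gamma$ factors continuously through $p$. If $p(s)=p(t)$ with $s<t$, then $\gamma|_{[s,t]}$ is nonconstant and tree-like, contrary to assumption. So $p$ is injective and runs monotonically through an arc isometric to an interval. For every partition $(t_j)$ of $[0,L]$, we obtain
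\[
\ell(g)=\sum_jd(p(t_{j-1}),p(t_j))\ge\sum_j\|\gamma(t_j)-\gamma(t_{j-1})\|\, .
\]
Together with \eqref{decay}, this gives
\begin{equation}\label{length1}
\ell(g)=L\, .
\end{equation}

It remains to replace the upper limit in \eqref{type} by a limit. This step is due to \cite{CLN,BG1}, and we include a short argument. Let $b_n=n!\,\|g_n\|_\epsilon$. By \eqref{supermult}, the set $J:=\{n\ge 1:b_n>0\}$ is closed under addition. Let $q$ be its greatest common divisor. We claim $q=1$.

Pick a finite dimensional $W\subset V^*$ such that $h:=g|_W\neq 1$, and give $W$ a Euclidean norm. If $q\ge 3$, then $T_h(e^{2\pi i/q}z)=T_h(z)$ shows that $T_h$ is bounded on two distinct lines through the origin. These divide the plane into sectors of opening less than $\pi$, so $T_h$ is constant by the theorems of Phragm\'en--Lindel\"of and Liouville. Lemma \ref{spintype} then gives $h=1$, a contradiction. If $q=2$, let $\beta\in\Gamma_{\ell(h)}$ be a path in $W^*$ with signature $h$. Then $-\beta$ also has signature $h$. By \eqref{geodesic} and Lemma \ref{tree}, the two signature curves coincide. So $\beta=-\beta$ and again $h=1$. This proves the claim.

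Consequently $J$ contains all integers from some $n_0$ on. Fix $m\in J$. Each large $n$ can be written as $km+r$ with $n_0\le r<n_0+m$, and then $b_n\ge b_m^kb_r$ with $b_r>0$. Hence $\liminf b_n^{1/n}\ge b_m^{1/m}$. By \eqref{typesup} and \eqref{length1}, $b_n^{1/n}$ tends to $L$. For any reasonable norms we have
\[
b_n\le n!\,\|S_n(\gamma)\|\le L^n\, ,
\]
and \eqref{lengthcon} follows.

\section{Proof of Theorem \ref{inversion}}

Identity \eqref{invcon1} follows from Lemma \ref{spintype} and \eqref{length1}. Functions in $\mathcal H_s$ have Fourier spectrum in $[0,2s]$. So they are entire, and evaluation at $w\in\C$ is a bounded map depending continuously on $w$.

Call an $N\times N$ matrix function inner if it is analytic and contractive on the upper half plane with unitary boundary values almost everywhere. For inner $\Theta,\Psi$, the inclusion $\Theta H^2\subset\Psi H^2$ holds precisely if $\Theta=\Psi\Xi$ with $\Xi$ inner. Let $p$ be the signature curve of $\gamma$ and set
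\[
\Theta_s(z):=e^{isz}T_{p(s)}(z)\, .
\]
Then $\det\Theta_s=e^{iNsz}$. By \eqref{spinbound} for $p(s)$, $p(s)^{-1}$ and $p(s)^{-1}p(L)$, the functions $\Theta_s$, $e^{2isz}\Theta_s^{-1}$ and $\Theta_s^{-1}\Theta_L$ are inner. Therefore
\begin{equation}\label{inv1}
H^2\ominus\mathcal H_s=\overline{e^{2isz}H^2+\Theta_LH^2}\subset\Theta_sH^2\, .
\end{equation}
We show that equality holds.

The left side of \eqref{inv1} is invariant under multiplication by $e^{iaz}$ for $a\ge 0$ and contains $e^{2isz}H^2$. By the Beurling--Lax theorem \cite{Lax}, it equals $\Psi H^2$ for an inner $\Psi$. Hence $e^{2isz}\Psi^{-1}$ is inner, and there are inner $\Lambda,\Xi$ with
\[
\Psi=\Theta_s\Lambda\, ,\qquad\Theta_L=\Psi\Xi\, .
\]
The scalar inner functions $\det\Lambda$ and $\det\Xi$ have product $e^{iN(L-s)z}$. So for some $\beta\ge 0$,
\[
|\det\Lambda(z)|=e^{-\beta\Im z}\, ,\qquad|\det\Xi(z)|=e^{-(N(L-s)-\beta)\Im z}\, .
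\]
We evaluate $\Theta_L^{-1}=\Xi^{-1}\Psi^{-1}$ at $iy$ and take the norm of the exterior power of order $N/2$, that is, the product of the $N/2$ largest singular values. As $T_g(iy)\in\Sigma$, these singular values of $\Theta_L(iy)^{-1}$ all equal $e^{Ly}\|T_g(iy)\|$. All singular values of $\Xi(iy)^{-1}$ are at least one, and $\|\Psi(iy)^{-1}\|\le e^{2sy}$. We obtain
\[
\big(e^{Ly}\|T_g(iy)\|\big)^{N/2}\le|\det\Xi(iy)|^{-1}e^{Nsy}=e^{(NL-\beta)y}\, .
\]
By \eqref{invcon1}, this forces $\beta=0$. A contraction with unimodular determinant is unitary, so the analytic function $\Lambda$ is a unitary constant.

Thus $\mathcal H_s=H^2\ominus\Theta_sH^2$. The reproducing kernel of this space has the Christoffel--Darboux form
\[
K_s(z,w)=\frac{I-\Theta_s(z)\Theta_s(w)^*}{2\pi i(\bar w-z)}\, .
\]
We have $\Theta_s(0)=I$ and $\Theta_s'(0)=i(sI+c(\gamma(s)))$. Letting first $w$ and then $z$ tend to zero gives \eqref{invcon2}.

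\section{Proof of Theorem \ref{moments}}

A random path of length at most $L$ is given by a Borel probability measure on $\Gamma_L$. The conditions are necessary by \eqref{decay} and \eqref{shuffle}.

Conversely, assume that they hold. We write products in the commutative shuffle algebra by juxtaposition. The form $\mu(uu')$ is positive semidefinite on this algebra. Let $w$ be a word of length $n\ge 1$ with letters of norm at most one, and set $r:=L^n/n!$. The shuffle power $w^m$ is a sum of $(mn)!/(n!)^m$ words of length $mn$ in the same letters. Hence $\ell(\mu)\le L$ gives
\[
\limsup_{m\to\infty}|\mu(w^m)|^{1/m}\le r\, .
\]
Fix $u$ in the algebra and set $a_m:=\mu(w^{2m}u^2)\ge 0$. By the Cauchy--Schwarz inequality,
\[
a_m^2\le\mu(w^{4m})\mu(u^4)\, ,\qquad a_m^2\le a_0a_{2m}\, .
\]
The first inequality gives $\limsup a_m^{1/m}\le r^2$. The second gives $a_1\le a_0^{1-1/m}a_m^{1/m}$ for $m=2,4,8,\dots$. Thus $a_1\le r^2a_0$, so multiplication by $w$ has norm at most $r$ on the Hilbert space defined by the form.

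After complexification, these commuting self-adjoint operators generate a commutative unital $C^*$-algebra, on which the empty word defines a state extending $\mu$. This state is an average of characters. Each character restricts to a tensor series satisfying (2) of Theorem \ref{range}, and so to an element of $S(\Gamma_L)$. Hence $\mu$ is a coefficientwise limit of expected signatures of finitely supported probability measures on $\Gamma_L$. A weak limit point of these measures has expected signature $\mu$.

\section{Proof of Theorem \ref{sharp}}

Let $e_1,e_2$ be the standard basis of $\R^2$. Given numbers $0<\epsilon_k\le 2^{-k}$, let $\gamma_m$ be the polygon starting at the origin with successive increments
\[
e_1,\ \epsilon_ke_2,\ -e_1,\ \epsilon_ke_2\, ,\qquad k=1,\dots,m\, .
\]
We choose $\epsilon_m$ recursively so that for all $n\ge 1$
\begin{equation}\label{sharp1}
n!\,\|S_n(\gamma_m)-S_n(\gamma_{m-1})\|_\pi\le 2^{-m}\omega_n^n\, .
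\end{equation}
This is possible for the following reason. The left side is at most $2(4m)^n$, so \eqref{sharp1} holds for all but finitely many $n$ regardless of $\epsilon_m$. For each remaining $n$, the left side tends to zero with $\epsilon_m$. By \eqref{sharp1}, the signatures $S(\gamma_m)$ converge to a group-like series $g$ with the required bound.

Suppose $g$ is the signature of a weakly geometric $p$-rough path $\mathbf X$, started at the origin. We test $\mathbf X$ against localized one-forms, a device also used in \cite{BGLY,Geng}. For a tuple $\phi=(\phi_1,\dots,\phi_n)$ of smooth functions on $\R$ and a path $\gamma=(x,y)$ starting at the origin, define
\[
I(\gamma,\phi):=\int\limits_{t_1<\dots<t_n}\prod_{j=1}^n\phi_j(x(t_j))\,dy(t_j)\, .
\]
We use two facts from \cite[Chapters 8--10]{FV}. For $p'>p$, the rough path $\mathbf X$ is a limit in $p'$-variation, and in particular a uniform limit, of Lipschitz paths $X_k$. The signature and the iterated integral $I$ extend continuously to such limits, and $I(\mathbf X,\phi)$ is continuous under local convergence of $\phi$ with all derivatives.

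Along $\gamma_m$, the coordinate $y$ is nondecreasing. Hence
\begin{equation}\label{sharp2}
\lim_{m\to\infty}I(\gamma_m,\phi)=\int\limits_{0<y_1<\dots<y_n<a}\prod_{j=1}^n\phi_j(u(y_j))\,dy_j\, ,
\end{equation}
where $a=2\sum_k\epsilon_k$ and $u$ takes the values $1,0,1,0,\dots$ on consecutive intervals of lengths $\epsilon_1,\epsilon_1,\epsilon_2,\epsilon_2,\dots$. If the $\phi_j$ are polynomials, then by \eqref{shuffle} the integral $I(\gamma,\phi)$ is a fixed finite linear combination of coefficients of $S(\gamma)$. So $I(\mathbf X,\phi)$ equals \eqref{sharp2} for polynomials, and by approximation for all smooth $\phi$.

Let $\chi\ge 0$ be smooth and supported in $[-1/4,1/4]$ with $\chi(0)=1$. Take $\phi_j(x)=\chi(x-1)$ for odd $j$ and $\phi_j(x)=\chi(x)$ for even $j$. Then \eqref{sharp2} is positive for every $n$. On the other hand, $I(X_k,\phi)$ vanishes unless the first coordinate of $X_k$ moves by at least $1/2$ on each of $n-1$ consecutive time intervals. The paths $X_k$ are equicontinuous, so for large $n$ this fails for all $k$. Then $I(\mathbf X,\phi)=0$. This contradiction proves Theorem \ref{sharp}.

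\section{Appendix: Nonlinear Fourier series as developments of polygons}

Let $V=\R^3$ and let $c$ be given by the Pauli matrices, with $c(e_3)$ diagonal. Up to elementary factors on the left and right, the one-sided orthogonal polynomials of \cite{AMT} in the variable $e^{2iz}$ are the entries of $Z\mathcal F_1\cdots Z\mathcal F_n$, where
\[
Z=e^{izc(e_3)}\, ,\qquad\mathcal F_j=\frac 1{\sqrt{1+|F_j|^2}}\begin{pmatrix}1&F_j\\-\overline{F_j}&1\end{pmatrix}\, .
\]
Set $U_j:=\mathcal F_1\cdots\mathcal F_j$ and define unit vectors $v_j$ by $c(v_j)=U_{j-1}c(e_3)U_{j-1}^{-1}$. Then
\[
Z\mathcal F_1\cdots Z\mathcal F_n=e^{izc(v_1)}\cdots e^{izc(v_n)}U_n=T_g(z)U_n\, ,
\]
where $g$ is the signature of the polygon with increments $v_1,\dots,v_n$. This polygon is reduced, because
\[
\langle v_j,v_{j+1}\rangle=\frac{1-|F_j|^2}{1+|F_j|^2}>-1\, .
\]
In this case \eqref{spinbound} is the growth estimate behind \cite[Lemma 6]{AMT}. The coefficient of $e^{-inz}$ in $T_g$ is the product of the projections $(I-c(v_j))/2$, which has norm $\prod_{j<n}(1+|F_j|^2)^{-1/2}>0$. So for such polygons, \eqref{invcon1} says that the $n$-th polynomial has degree exactly $n$. A general path has no leading coefficient, and the four point condition in Lemma \ref{spintype} takes its place.

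\end{document}
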